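\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cT}{\mathcal{T}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\bi}{\mathbf{i}}\newcommand{\bj}{\mathbf{j}}

\title{A Moonshine Module for $E_8(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gauging the extraspecial group $2^{1+14}_+$ in the vertex operator algebra (VOA) of the rank 128 Barnes--Wall lattice has been proposed as a way to remove all Virasoro primaries of weights 1, 2 and 3. This paper determines the symmetry of the resulting holomorphic VOA. The construction involves a lift of the group and a choice of discrete torsion, and we show that exactly one choice respects all isometries of the lattice. We build it from a second lattice, where a hidden automorphism of order 3 can be seen. We then prove that its full automorphism group is the finite simple group $E_8(2)$. The primaries of weight 4 form the smallest nontrivial complex representation of that group, of dimension $545\,925\,250$. Thus this VOA does for $E_8(2)$ what the Moonshine module does for the Monster.
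\end{abstract}

\section{Introduction}

This paper uses the tensor categories attached to orbifolds in order to find hidden symmetries of a vertex operator algebra (VOA).

The model is the Moonshine module $\cV^\natural$ \cite{FLM}. It is \textit{holomorphic}, i.e.\ it is strongly rational and has only one simple module. Its construction from the Leech lattice shows only a group $2^{1+24}.Co_1$ of automorphisms, but a triality enlarges this to the Monster. Its \textit{minimal weight}, the least positive weight of a Virasoro primary, is 2, and the primaries of that weight form the smallest nontrivial representation of the Monster.

The problem we consider is whether this happens again at higher minimal weight. Witten \cite{Wi} suggested that the Monster itself might act on extremal VOAs of larger central charge. H\"ohn \cite{Ho} ruled this out at $c=48$, under standard assumptions on orbifolds. The closest positive result we know is due to Shimakura \cite{Sh}: the $\Z/2$-orbifold of the rank 32 Barnes--Wall lattice VOA has automorphism group $2^{27}.E_6(2)$. There the minimal weight is still 2, and the group is not simple.

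Nonabelian orbifolds with few states of low weight were studied by Gem\"unden--Keller \cite{GK}. Keller--Roberts--Roberts \cite{KRR} then proposed gauging the extraspecial group $E=2^{1+14}_+$ in the VOA $\cV_L$ of the rank 128 Barnes--Wall lattice. They showed that this gives minimal weight 4, provided the anomaly vanishes, which they conjectured. Ji--Tian \cite{JT} recently obtained nonchiral versions, in which the left and right anomalies cancel. To our knowledge the automorphism group of the holomorphic theory has been neither determined nor predicted.

We determine it here. There is a unique way to gauge $E$ which respects all isometries of $L$ (Theorem \ref{canon}). For the resulting VOA $\cV$, our main result (Theorem \ref{main}) is that
$$\Aut(\cV)\cong E_8(2)\,,\qquad \sum_n\dim\cV_n\,q^n=1+q^2+q^3+(2+545\,925\,250)\,q^4+\cdots,$$
and that $E_8(2)$ is irreducible on the weight 4 primaries. The familiar decomposition $196883=299+98280+98304$ into oscillator, lattice and twisted states becomes
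\begin{equation}\label{count}545\,925\,250=2795+4\,922\,775+8255\cdot2^{16}.\end{equation}
No conjecture is assumed. The classification of finite simple groups is used once, to name the group after we have shown that it is finite and simple.

Following Gannon--Riesen \cite{GR}, we treat an orbifold through its category of twisted modules, so that the possible outcomes lie on torsors over cohomology groups. They construct actions by taking fixed points under a larger group and extending back along \'etale algebras. Obstructions are then seen to vanish because the VOA exists. Our construction is similar, using a group $G$ of order $2^{23}$ which has $E$ as a quotient and acts on a second lattice VOA $\cV_N$. The anomaly of $E$ never has to be computed. Two older ideas are also borrowed. Obtaining triality from copies of $\SL_2(\C)$ is due to \cite{FLM} (see also \cite{DGM}). Controlling a full automorphism group through a 2-local subgroup follows Tits' treatment of the Monster \cite{Ti}.

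Section 2 collects background. In Section 3 we lift $E$ to $\cV_L$ and count states of low weight. Section 4 constructs $\cV$ together with its triality $\tau$. Section 5 shows that the lattice isometries survive, giving a group $P$ of shape $2^{14+64}.\Omega^+_{14}(2)$. Section 6 identifies $\Aut(\cV)$. One calculation with alternating forms is left to the Appendix.

$$\begin{tikzpicture}
\node (L) at (0,0) {$\cV_L$};\node (V) at (3,0) {$\cV$};\node (N) at (6,0) {$\cV_N$};
\node (E) at (1.5,-1.2) {$\cV_L^E$};\node (G) at (3,-2.4) {$\cV_M^E=\cV_N^G$};
\draw[->] (E)--(L);\draw[->] (E)--(V);\draw[->] (G)--(E);\draw[->] (G)--(V);\draw[->] (G)--(N);
\end{tikzpicture}$$
\textbf{Figure 1: Two descriptions of $\cV$.} Arrows are inclusions, and $M$ is a common sublattice of $L$ and $N$. The group $P$ is the stabilizer of $\cV_L^E$. The triality $\tau$ preserves $\cV_N^G$ but moves $\cV_L^E$.

\section{Background}

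\subsection{Holomorphic orbifolds and their partners}

We follow the conventions of \cite[Section 2]{GR}. Call a strongly rational VOA \textit{positive} if its simple modules other than the vacuum have positive conformal weight. Its conformal extensions then correspond to the connected \'etale algebras in its module category, and modules of an extension correspond to local modules \cite{HKL,CKM}. These extensions are again strongly rational and positive.

Let $\cW$ be holomorphic and $G$ a finite 2-group of automorphisms. Then $\cW^G$ is strongly rational \cite{CM,McR}. Assume it is positive. The Dijkgraaf--Witten conjecture, proved in \cite[Theorem 6.2]{DNR} and \cite[Theorem 3.1]{GR}, says:

\begin{theorem}\label{dw} The $G$-twisted $\cW$-modules form the category $\mathbf{Vec}_G^\omega$ for some $[\omega]\in H^3(G,\C^\times)$, and $\mathbf{Mod}\,\cW^G\cong\cZ(\mathbf{Vec}_G^\omega)$.\end{theorem}

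The class $[\omega]$ is the \textit{anomaly}. It is trivial on a subgroup $\langle g\rangle$ of order 2 iff the $g$-twisted module has weights in $\frac12\Z$ \cite[Section 3.2]{GR}.

Each simple $\cW^G$-module lies in the simple $g$-twisted $\cW$-module for $g$ in a unique conjugacy class, which we call its \textit{degree}. The modules of degree 1 form $\mathbf{Rep}\,G$, and $\cW$ is the algebra of functions $\mathrm{Fun}(G)$ there. Degrees can be read off from double braidings with $\mathbf{Rep}\,G$. So for $H$ normal in $G$, the constituents of a $gH$-twisted $\cW^H$-module have degrees meeting $gH$.

A \textit{partner} of $(\cW,G)$ will mean a holomorphic extension $\cV$ of $\cW^G$ whose degree 1 part is just $\cW^G$. Let $\cT(\cW,G)$ be the set of partners, up to isomorphisms which are the identity on $\cW^G$. Holomorphic extensions correspond to indecomposable module categories over $\mathbf{Vec}_G^\omega$, i.e.\ to subgroups $H$ with a trivialization of $\omega|_H$, and the degree 1 part is then $\cW^H$ (see \cite{DS} and \cite[Corollary 2]{EG}). Partners are the case $H=G$. We need the following consequences.

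\smallskip\noindent\textbf{(P1)} Partners exist iff $[\omega]$ is trivial, and then $\cT(\cW,G)$ is a torsor over $H^2(G,\C^\times)$. The normalizer of $G$ in $\Aut(\cW)$ acts on the twisted modules by tensor autoequivalences. It therefore fixes $[\omega]$ and acts affinely on this torsor. An element fixes $[\cV]$ iff its restriction to $\cW^G$ extends to $\cV$.

\smallskip\noindent\textbf{(P2)} Given a partner $\cV$, we can identify $\mathbf{Mod}\,\cW^G$ with $\cZ(\mathbf{Vec}_G)$ so that $\cV$ is the group algebra $\C G$, with its usual grading and the conjugation action. So $\cV$ has one simple summand of each degree. The automorphisms of $\cV$ trivial on $\cW^G$ form $\Hom(G,\C^\times)$, with $\chi$ acting in degree $g$ by $\chi(g)$.

\smallskip\noindent\textbf{(P3)} Suppose also that $G/H$ is abelian, and put $Z_H=\Hom(G/H,\C^\times)$. Then $\cV^{Z_H}=\C H$. The algebras $\C H$ and $\mathrm{Fun}(G/H)=\cW^H$ commute, and $\cY_H=\C H\otimes\mathrm{Fun}(G/H)$ is a partner of $(\cW,H)$. The group $G/H$ acts on $\cY_H$ through the second factor, with fixed points $\cV^{Z_H}$. The simple $\cV^{Z_H}$-modules are the $\C[gH]\otimes\chi$ with $\chi\in Z_H$, since these are inequivalent local modules and exhaust the global dimension $|G/H|^2$. Those with $g\in H$ are the summands of $\cY_H$.

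\begin{lemma}\label{extend} Suppose $G$ is faithful on $\cW_n$, and every simple $\cW^G$-module of conformal weight at most $n$ occurs in $\cW$. Then restriction gives $N_{\Aut(\cW)}(G)/G\cong\Aut(\cW^G)$.\end{lemma}

\begin{proof} The simple modules of conformal weight at most $n$ generate $\mathbf{Rep}\,G$, so any automorphism of $\cW^G$ preserves this subcategory. Up to isomorphism $\mathrm{Fun}(G)$ is its only connected \'etale algebra of dimension $|G|$, and the automorphism group of that algebra is $G$. Hence the automorphism extends to $\cW$, uniquely up to $G$, and the extensions normalize $G$.\end{proof}

\subsection{Lattice vertex operator algebras}

Let $\Lambda$ be even and positive definite. The VOA $\cV_\Lambda$ is built from Heisenberg modes and vectors $e^v$, using any bilinear $\varepsilon:\Lambda\times\Lambda\to\F_2$ with $\varepsilon(v,v)=\frac12v\cdot v$. An isometry $\sigma$ lifts by $e^v\mapsto(-1)^{\eta(v)}e^{\sigma v}$, for any quadratic form $\eta$ with polarization $\sigma^*\varepsilon-\varepsilon$. Any two lifts differ by an element of the torus $T_\Lambda=\Hom(\Lambda,\C^\times)$. If $\Lambda$ has no roots then $\Aut(\cV_\Lambda)=T_\Lambda.\mathrm{O}(\Lambda)$ \cite{DN}.

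Let $\Lambda$ be self-dual, and let $g$ be a finite order lift of an isometry with eigenvalues $e^{2\pi\mathrm{i}r_j}$, $0\le r_j<1$. The simple $g$-twisted module is described in \cite{BK}. Its weights are at least $\rho_g$, and its weight $\rho_g$ space has dimension at most $d_g$, where
\begin{equation}\label{tw}\rho_g=\tfrac14\sum_jr_j(1-r_j)\,,\qquad d_g^2=[\Lambda\cap(\Lambda^g)^\perp:(1-g)\Lambda]\,.\end{equation}
If $gh=-h$ for a unit vector $h$, then the zero mode of $\frac12h_{-1}^2\mathbf 1$ has eigenvalues in $\frac1{16}+\frac12\Z$ on this module. For $g=\exp(2\pi\mathrm{i}\lambda(0))\in T_\Lambda$ the twisted module is $\cV_{\Lambda+\lambda}$, up to a sign convention on $\lambda$. In particular, all the orbifolds below are positive.

\subsection{Coprime action}

Put $U=\F_2^7$. Identifying $U$ with the field $\F_{128}$, let $\Sigma\le\GL(U)$ be its multiplicative group, and let $F=\Sigma\rtimes\Z/7$ be the extension by the Galois group. Then $|F|$ is odd and $\mathrm{End}_F(U)=\F_2$. Taking invariants under a group of odd order is exact on $\F_2$-modules.

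\begin{lemma}\label{singer} For $1\le k\le6$, no $\Sigma$-subquotient of $U^{\otimes k}$ or $(U^*)^{\otimes k}$ has a nonzero fixed vector.\end{lemma}

\begin{proof} A generator of $\Sigma$ has eigenvalues $\zeta^{\pm s}$, where $\zeta$ has order 127 and $s$ is a sum of $k$ powers of 2. Merge equal terms, using $2^7\equiv1$. Then $s$ is congruent mod 127 to a sum of between one and six distinct numbers from $1,2,\ldots,64$, so $s\not\equiv0$.\end{proof}

If a group acts on an affine space over $\F_2$ with an orbit of odd length, then the sum of that orbit is a fixed point. In particular a group of odd order always has a fixed point.

For an elementary abelian 2-group $A$ with coordinates $x_i$, a basis of $H^3(A,\C^\times)$ is given by the cocycles $(-1)^{x_iy_jz_k}$ with $i=j=k$, $i<j=k$ or $i<j<k$ \cite{dW}. So $H^3(A,\C^\times)$ is a quotient of $(A^*)^{\otimes3}$. The corresponding functions $x_ix_jx_k$ are linearly independent, so a class which is trivial on all subgroups of order 2 is trivial.

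\subsection{The Barnes--Wall lattice}

Let $R_k$ be the Reed--Muller code of polynomial functions $U\to\F_2$ of degree at most $k$. It is spanned by the indicator functions of the $(7-k)$-flats, i.e.\ the affine subspaces of that dimension. Translations act on it, with coinvariants $R_k/R_{k-1}=\Lambda^kU^*$. The codes $R_1,R_3,R_5$ have dimensions $8,64,120$, and $R_3$ is doubly even and self-dual.

Give $\mathbb{R}^U$ the orthonormal basis $\delta_u$, and write $\delta_\Phi=\sum_{u\in\Phi}\delta_u$. For $f:U\to\F_2$ put $\lambda_f=\delta_{\mathrm{supp}f}/\sqrt8$. The \textit{Barnes--Wall lattice} $L$ is spanned by the vectors
\begin{equation}\label{gens}2^{(3-k)/2}\,\delta_\Phi\,,\qquad\Phi\text{ a $k$-flat},\quad k=0,2,4,6\,.\end{equation}
Let $D$ be the group of sign changes $(-1)^f$, $f\in R_1$, and let $E=D\rtimes U$, with $U$ acting by translations. Then $E$ is extraspecial of order $2^{15}$ and is irreducible on $\C^U$. Squaring gives the quadratic form $q(f,u)=f(u)$ on $\bar E=E/\{\pm1\}=U^*\oplus U$. Call its polarization $b$. There are 8255 nonzero singular vectors and 8128 nonsingular ones.

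We use the following classical facts \cite{BE,Gr}.

\smallskip\noindent\textbf{(BW1)} $L$ is even and self-dual, with minimal norm 8. Its $256\cdot4\,922\,775$ minimal vectors form one $\mathrm{O}(L)$-orbit.

\smallskip\noindent\textbf{(BW2)} $E$ is normal in $\mathrm{O}(L)$, and the action on $\bar E$ identifies $\mathrm{O}(L)/E$ with the simple group $\Omega=\Omega_{14}^+(2)$. The group $\mathrm{O}(L)$ contains $\GL(U)$ and all $(-1)^f$ with $f\in R_2$.

\smallskip\noindent\textbf{(BW3)} $L':=\sum_{g\in E}(1-g)L$ equals $(1-g)L$ for each $g\in E$ of order 4. So $L'\cong\sqrt2L$, and by duality $(1-g)L'\subseteq2L$ for all $g\in E$.

\smallskip The maximal elementary abelian subgroups of $E$ correspond to the maximal totally singular subspaces of $\bar E$, so form two $\mathrm{O}(L)$-classes. One contains $D$. The other contains the group $D'$ generated by one translation $u_0\ne0$ and its centralizer in $D$. The stabilizer of $\bar D$ in $\Omega$ is a parabolic subgroup $K\rtimes\GL(U)$, so has odd index. Here $K$ consists of the maps $(f,u)\mapsto(f+au,u)$ with $a:U\to U^*$ alternating. It is the image of the sign changes from $R_2$, and it also stabilizes $\bar D'$.

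The 64-dimensional $\F_2\Omega$-module $S=L/L'$ is a half-spin module, and in particular is irreducible. Indeed, the only other irreducibles of dimension at most 64 have dimension 1 or 14 \cite{Lu1}. Over $\overline{\F}_2$, each nontrivial character of $\Sigma$ occurs once in $L/2L$ and the trivial one twice, so these other irreducibles could contribute at most 16 dimensions. Finally, $\sqrt8\delta_0\notin L'$ is fixed by $F$. Hence $S$ and its dual $S^*\le T_L$ have nonzero $F$-fixed vectors.

\section{Warm-up: Lifting the extraspecial group}

The orbifold by $E$ and its low weight spectrum were first studied in \cite{KRR}. We need a lift of $E$ which is compatible with all of $\mathrm{O}(L)$, so we construct one directly.

\subsection{The invariant lift}

\begin{proposition}\label{lift} $E$ lifts isomorphically to a subgroup of $\Aut(\cV_L)$ whose normalizer $\cN$ is an extension $S^*.\mathrm{O}(L)$. The group $\cN$ permutes the vectors $\pm e^v$, and the lift of $g\in E$ sends $e^v$ to $e^{gv}$ for every minimal $v$. Any lift of $E$ whose normalizer maps onto $\mathrm{O}(L)$ is $T_L$-conjugate to this one.\end{proposition}

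\begin{proof} For $g\in E$ put $\beta_g(v,w)=v\cdot(1+g)w$ mod 2. By (BW3) this is a bilinear form on $S$, and $\beta_{gh}=\beta_g+\beta_h$. We claim that $\beta_g$ is the polarization of a unique quadratic form $\eta_g$ on $S$ vanishing on all minimal vectors.

Uniqueness holds because the minimal vectors span. For existence we may assume that $g$ is an involution, since these generate $E$. Take
$$\eta_g(v)=\tfrac14|(1+g)v|^2=\tfrac12(v\cdot v+v\cdot gv)\pmod2\,.$$
By (BW3) this is well defined on $S$, and its polarization is $\beta_g$. For minimal $v$ we have $v\cdot gv\in\{0,\pm8\}$, as is clear for $v=\sqrt8\delta_0$. So $\eta_g(v)=0$, proving the claim. By uniqueness, $g\mapsto\eta_g$ is additive and $\mathrm{O}(L)$-equivariant.

The subspace $L'/2L$ of $L/2L$ is totally singular. Taking $\varepsilon$ lower triangular, in a basis beginning with a basis of $L'/2L$, we get $\varepsilon(L',L)=0$. Then $\varepsilon(v,w')=v\cdot w'$ for $w'\in L'$, so
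$$\varepsilon(gv,gw)=\varepsilon(v,gw)=\varepsilon(v,w)+\beta_g(v,w)\,.$$
Thus $e^v\mapsto(-1)^{\eta_g(v)}e^{gv}$ lifts $g$. These lifts form a group, since $E$ is trivial on $S$.

For $\sigma\in\mathrm{O}(L)$, the form $\sigma^*\varepsilon-\varepsilon$ is alternating and descends to $S$. So $\sigma$ can be lifted using a quadratic form on $S$. That form is $E$-invariant, so this lift normalizes the lift of $E$. An element of $T_L$ normalizes the lift iff it centralizes it, i.e.\ iff it lies in $S^*$. This gives $\cN$.

Lifts up to $T_L$-conjugacy are classified by $H^1(E,T_L)$, and it remains to see that $H^1(E,T_L)^F=0$. Any cocycle $t$ can be normalized by $t_{-1}=1$. It then factors through $\bar E$ and takes values in $T_L[2]\cong L/2L$. For $g$ of order 4, $t_g$ is killed by $1+g$, so lies in $S^*\cong L'/2L$. Such $g$ generate $E$. Hence $H^1(E,T_L)$ is the quotient of $\Hom(\bar E,S^*)$ by the remaining coboundaries, a copy of $T_L[2]/S^*\cong S$. The multiplicities of $U$ and $U^*$ in the $\Sigma$-module $S^*$ add up to the multiplicity of $U$ in $L/2L$, which is 1. So $\dim\Hom_F(\bar E,S^*)\le1$, while $S^F\ne0$.\end{proof}

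From now on $E$ denotes this lift as well. By the Schur--Zassenhaus theorem we can also fix a lift of $F$ to $\cN$.

\subsection{States of low weight}

\begin{proposition}\label{low} The simple $\cV_L^E$-modules of degree $g\ne1$ have conformal weight at least $4$, and at least $6$ unless $g$ is a noncentral involution. Any partner $\cV$ of $(\cV_L,E)$ has $\cV_1=0$, $\dim\cV_2=\dim\cV_3=1$ and $\dim\cV_4\le2+545\,925\,250$.\end{proposition}

\begin{proof} Noncentral elements of $E$ have trace 0. So \eqref{tw} gives $\rho_g=4,6,8$ for a noncentral involution, an element of order 4, and $-1$ respectively.

Consider the Heisenberg part of $\cV_L^E$. Invariants involve an even number of modes. By irreducibility, those with two modes contribute $1,1,2$ dimensions in weights $2,3,4$. A quartic monomial in the coordinates is $D$-invariant iff its four indices sum to 0. Up to translation there are $1+127+2667=2795$ of these, one for each subspace of $U$ of dimension at most 2. The minimal vectors lie in $E$-orbits of length 256, so they contribute $4\,922\,775$ dimensions in weight 4.

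There are 8255 conjugacy classes $\{\pm g\}$ of noncentral involutions in $E$, all conjugate under $\mathrm{O}(L)$. By (P2) and \eqref{count} it suffices to show $d_g\le2^{16}$ when $g$ is the sign change on a 6-flat $\Psi$. Let $\pi$ be the projection to $\mathbb{R}^\Psi$. Then $\pi L$ is dual to $L\cap\mathbb{R}^\Psi$ and $(1-g)L=2\pi L$, so $d_g^2=2^{64}\det\pi L$. By \eqref{gens}, $\pi L$ contains $\sqrt8\Z^\Psi$ and the vectors $2^{(2-k)/2}\delta_\Phi$ for all $k$-flats $\Phi\subset\Psi$, $k=1,3,5$. These flats span binary codes of dimensions $63,42,7$. Hence $[\pi L:\sqrt8\Z^\Psi]\ge2^{112}$ and $\det\pi L\le2^{192-224}$, as needed.\end{proof}

\section{Triality and the construction of $\cV$}

We have not yet shown that $(\cV_L,E)$ has a partner. This section produces one which comes with an extra automorphism.

\subsection{A second lattice}

Let $M_0\subset M_2\subset M$ be the sublattices of $L$ spanned by the vectors \eqref{gens} with $k\le0,2,4$ respectively. Rescaling coordinates and reducing mod 2 gives surjections
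\begin{equation}\label{filt}M_2/M_0\to R_5\,,\qquad M/M_2\to R_3\,,\qquad L/M\to R_1\,.\end{equation}
They are isomorphisms, because $[L:M_0]=2^{192}$. These sublattices are $EF$-stable, and $D$ acts trivially on the three quotients. The cosets of $M$ in $L$ are the $M+\lambda_f$, $f\in R_1$.

Let $N=\{x/\sqrt2:x\in\Z^U,\ x\bmod2\in R_3\}$. This lattice is even, self-dual and $EF$-stable, and it contains $M$ with index $2^8$. Its roots $\alpha_u=\sqrt2\delta_u$ give 128 commuting copies of $\mathfrak{sl}_2$ in $(\cV_N)_1$. So a choice of root vectors defines an action of $\SL_2(\C)^U$ on $\cV_N$. A central element with support in $R_3$ acts trivially, since $R_3$ is self-dual.

Put $\bi=\left({\mathrm{i}\atop0}{0\atop-\mathrm{i}}\right)$ and $\bj=\left({0\atop-1}{1\atop0}\right)$. For $f:U\to\F_2$ let $\bi^f$ have components $\bi$ on the support of $f$ and 1 elsewhere, and define $\bj^f$ likewise. Then $\bi^f=\exp(2\pi\mathrm{i}\lambda_f(0))$, and $\bj^f$ lifts the isometry $(-1)^f$. Whenever $fg\in R_3$, we have on $\cV_N$
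\begin{equation}\label{rel}\bi^f\bi^g=\bi^{f+g}\,,\qquad\bj^f\bj^g=\bj^{f+g}\,,\qquad\bi^f\bj^g=\bj^g\bi^f\,.\end{equation}
So $I=\{\bi^f:f\in R_1\}$ and $J=\{\bi^f\bj^g:f,g\in R_1\}$ are elementary abelian, of orders $2^8$ and $2^{16}$. Since $\lambda_f\in L$ for $f\in R_1$, the group $I$ fixes $\cV_M$. Comparing indices gives $\cV_N^I=\cV_M$. We identify the copies of $\cV_M$ in $\cV_L$ and $\cV_N$ by a map which is the identity on the Heisenberg algebra.

\begin{lemma}\label{match} The action of $UF\le\cN$ on $\cV_M$ extends to an action on $\cV_N$. The root vectors can be chosen so that $UF$ permutes them, and so that $\bj^f$ agrees on $\cV_M$ with $(-1)^f\in E$ for all $f\in R_1$.\end{lemma}

\begin{proof} Each element of $UF$ extends to $\cV_N$, since characters of $M$ extend to $N$. The extensions form a group $I.UF$, whose class lies in $H^2(UF,R_1)=H^2(U,R_1)^F$. The module $R_1$ is an extension of $U^*$ by $\F_2$, and $H^2(U,\F_2)=\mathrm{Sym}^2U^*$. So this cohomology group vanishes by Lemma \ref{singer}, and we may choose a splitting.

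$F$ acts on $e^{2\alpha_0}$ by signs and has odd order, so it fixes $e^{\alpha_0}$. The $U$-translates of $e^{\alpha_0}$ are therefore root vectors permuted by $UF$. We are still free to rescale them by a common factor.

Now $(J\rtimes U)/I$ is a second lift of $E$ to $\Aut(\cV_M)$. It differs from the first by an $F$-equivariant cocycle $t:E\to T_M$ which is trivial on $U$. We must arrange that $t=1$.

Since $-1$ is central, $t_{-1}$ is fixed by $UF$. It thus takes the same value on all $2\alpha_u$, and after rescaling we may assume it is trivial on $M_0$. A $U\Sigma$-invariant character of $R_5$ or $R_3$ factors through $\Lambda^5U^*$ or $\Lambda^3U^*$, so is trivial by Lemma \ref{singer}. Hence $t_{-1}=1$ by \eqref{filt}.

Thus $t$ factors through the abelian group $\bar E$. For $f\in U^*\subset R_1$, its value $t_f$ at $(-1)^f$ is then fixed by $U$. Both lifts of $(-1)^f$ fix $e^{2\alpha_0}$, since $f(0)=0$. So $t_f$ is trivial on $M_0$. Then $f\mapsto t_f|_{M_2}$ is a $\Sigma$-homomorphism $U^*\to R_5^*$. The space of all homomorphisms is filtered by the $U\otimes\Lambda^kU$, $0\le k\le5$, so this one vanishes by Lemma \ref{singer}. The same argument on $M/M_2\cong R_3$ gives $t_f=1$.\end{proof}

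Put $G=J\rtimes U$. By the lemma,
$$G/I=E\,,\qquad\cV_N^J=\cV_M^D\,,\qquad\cV_N^G=\cV_M^E\,.$$
Let $\tau\in\SL_2(\C)$ be an element of order 3 with $\tau\bi\tau^{-1}=\bj$ and $\tau\bj\tau^{-1}=\bi\bj$, acting diagonally on $\cV_N$. It commutes with $UF$, and normalizes $J$ without nontrivial fixed points.

\subsection{Gauging the abelian subgroup}

\begin{proposition}\label{Y} There is a partner $\cY$ of $(\cV_N,J)$ whose part with degrees in $I$ is $\cV_L^D$. It carries an action of $UF\times\langle\tau\rangle$ which extends the action on $\cV_N^J$, and also extends the action of $UF\le\cN$ on $\cV_L^D$.\end{proposition}

\begin{proof} An involution $\bi^f\bj^g\in J$ is conjugate under $\SL_2(\C)^U$ to $\bi^h$, where $h=f+g+fg\in R_2$. The support of $h$ has size 64, 96 or 128, and $2\lambda_h\in N$. So $\cV_{N+\lambda_h}$ has weights in $\frac12\Z$. By Section 2.3, the anomaly of $J$ is trivial.

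By Theorem \ref{dw}, the simple $\cV_N^J$-modules therefore form under fusion an $\F_2$-space $A$ of dimension 32. It has the quadratic form $\kappa$ given by twice the conformal weight. The degree map $A\to J$ has kernel $J^*$. Hence $\tau$ is fixed-point free on $A$, and $1+\tau+\tau^2=0$ there.

The extension $\cV_L^D=\bigoplus_{f\in R_1}\cV_{M+\lambda_f}^D$ of $\cV_N^J$ corresponds to a totally singular $UF$-stable subspace $\ell\le A$. Each summand is nonzero, as each coset contains a vector with trivial stabilizer in $D$. The summand labelled $f$ occurs in $\cV_{N+\lambda_f}$, so has degree $\bi^f$. The summand labelled 0 is the vacuum. Thus the degree map gives $\ell\cong I$.

Consider the bilinear form $(x,y)\mapsto\kappa(x+\tau y)$ on $\ell$. It is $\Sigma$-invariant. It is alternating, since $\kappa(x+\tau x)=\kappa(\tau^2x)=0$. As $\Lambda^2\ell\cong U^*\oplus\Lambda^2U^*$ over $\Sigma$, it vanishes by Lemma \ref{singer}. So $\ell+\tau\ell$ is totally singular. It is stable under $UF\times\langle\tau\rangle$ and maps isomorphically to $J$. Let $\cY$ be the corresponding partner. It contains $\cV_L^D$.

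By (P1) and (P2), an extension $J^*.(UF\times\langle\tau\rangle)$ acts on $\cY$. Since $\tau$ is fixed-point free on $J^*$, the centralizer of a lift of $\tau$ is a complement to $J^*$. This gives the action.

We now have two actions of $UF$ on $\cV_L^D$ which agree on $\cV_M^D$. They differ by a class in $H^1(UF,\ell^*)=H^1(U,R_1^*)^F$. The sequence $0\to U\to R_1^*\to\F_2\to0$ does not split over $U$. It gives an exact sequence
$$0\to\F_2\to\mathrm{End}_F(U)\to H^1(U,R_1^*)^F\to(U^*)^F=0\,,$$
so the class vanishes. After composing the embedding $\cV_L^D\to\cY$ with an element of $\ell^*$, the two actions agree.\end{proof}

\subsection{Gauging the translations}

\begin{theorem}\label{exist} There is a holomorphic VOA $\cV$ which is a partner of both $(\cV_L,E)$ and $(\cV_N,G)$. The two notions of degree are related by $G\to G/I=E$. The action of $F$ on $\cV_L^E$ and the action of $\tau$ on $\cV_N^G$ both extend to $\cV$.\end{theorem}

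\begin{proof} The anomaly of $U$ on $\cY$ is a $\Sigma$-fixed vector in a quotient of $(U^*)^{\otimes3}$, so is trivial. The group $F\times\langle\tau\rangle$ has odd order, so it fixes some $[\cV]\in\cT(\cY,U)$. Its action on $\cY^U\supset\cV_L^E\supset\cV_N^G$ then extends to $\cV$, by (P1) and Schur--Zassenhaus.

Regard $\cV$ as a $\cV_N^G$-module. The summand which lies in the $u$-twisted $\cY$-module has degrees in $uJ$. So the part with degrees in $J$ is $\cY^U$. By Proposition \ref{Y}, the part with degrees in $I$ is $(\cV_L^D)^U=\cV_L^E$, and the part of degree 1 is $\cV_N^G$. Thus $\cV$ is a partner of $(\cV_N,G)$.

For $g\in E$, a $g$-twisted $\cV_L$-module is in particular a $g$-twisted module of $\cV_M=\cV_N^I$. So its $\cV_N^G$-constituents have degrees lying over $g$. This relates the two degrees, and the case $g=1$ shows that $\cV$ is a partner of $(\cV_L,E)$.\end{proof}

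By (P1), the anomaly of our lift of $E$ must then be trivial.

For the rest of the paper put $\Gamma=\Aut(\cV)$, and fix an extension $\tau\in\Gamma$ of order 3. By (P2), $\Gamma$ contains the elementary abelian groups
$$Z=\Hom(E,\pm1)\cong2^{14}\ \le\ X=\Hom(G,\pm1)\cong2^{21}\,.$$
We use $b$ to identify $Z$ with the quadratic space $\bar E$. The abelianization of $G$ is $U^*\oplus U^*\oplus U$, where $(f,g,u)$ is the class of $\bi^f\bj^gu$. The triality normalizes $X$, acting dually to
\begin{equation}\label{tau}(f,g,u)\mapsto(g,f+g,u)\,.\end{equation}
Since $Z$ is the annihilator of the first summand, $X=Z\cdot\tau Z\tau^{-1}$. Also $\tau$ centralizes $Z_D=\Hom(G/J,\pm1)$.

\section{The symmetries coming from the lattice}

Let $P\le\Gamma$ be the stabilizer of the subalgebra $\cV_L^E$, and write $\cT=\cT(\cV_L,E)$. Lemma \ref{extend} applies with $n=1$, by Proposition \ref{low}. So $P/Z$ is the stabilizer of $[\cV]\in\cT$ in $\cN/E=S^*.\Omega$. We will show that this is all of $\cN/E$.

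\subsection{Recognizing elements of $P$}

\begin{lemma}\label{norm} If $H\le E$ is $\mathrm{O}(L)$-conjugate to $D'$, then $N_\Gamma(Z_H)\le P$.\end{lemma}

\begin{proof} The group $H$ has an orthonormal basis of eigenvectors $h_1,\ldots,h_{128}$, with distinct characters. For $H=D'$ they are the $(\delta_u\pm\delta_{u+u_0})/\sqrt2$. Since $L\subset\frac1{\sqrt8}\Z^U$, we get $h_j\cdot L\subseteq\frac14\Z$ for $D'$, and hence for every $H$.

Form $\cY_H$ as in (P3). By Proposition \ref{low}, its weight 2 space is that of $\cV_L^H$. This is spanned by the commuting Virasoro vectors $\omega_j=\frac12(h_j)_{-1}^2\mathbf1$, which $E/H$ permutes regularly. The $\omega_j/2$ are the primitive idempotents of the weight 2 algebra, so every automorphism of $\cY_H$ permutes them.

On $\cV_L^H$, the eigenvalues of the zero mode of $\omega_j$ lie in $k^2/32+\Z$ with $k\in\Z$. None of them lies in $\frac1{16}+\frac12\Z$, since 2 is not a square mod 16. On the other hand, each $g\ne1$ in $H$ negates some $h_j$. On the summand of degree $g$, all eigenvalues for that $\omega_j$ lie in $\frac1{16}+\frac12\Z$. Therefore every automorphism of $\cY_H$ preserves $\cV_L^H$.

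Now let $\gamma\in N_\Gamma(Z_H)$. It preserves $\cV^{Z_H}=\cY_H^{E/H}$. By (P3) and Proposition \ref{low}, the simple modules of this VOA which do not occur in $\cY_H$ have conformal weight at least 4. So Lemma \ref{extend} applies with $n=2$, and the restriction of $\gamma$ extends to $\cY_H$. Thus $\gamma$ preserves $\cV_L^H\cap\cV^{Z_H}=\cV_L^E$.\end{proof}

\subsection{Invariance of the discrete torsion}

\begin{theorem}\label{canon} The class $[\cV]$ is fixed by $\cN$, so $P$ has shape $Z.S^*.\Omega$. Up to conjugation by $T_L$, $(E,[\cV])$ is the only pair of a lift and a partner which is preserved by some lift of each isometry of $L$.\end{theorem}

\begin{proof} $\cT$ is a torsor over the $\F_2$-space $H^2(E,\C^\times)$, which has no nonzero $F$-fixed vectors by Lemma \ref{app}. So $[\cV]$ is the unique $F$-fixed point of $\cT$.

Since $S^*$ centralizes $E$, it acts on $\cT$ by translations. This gives an $\Omega$-map $S^*\to H^2(E,\C^\times)$. Its kernel contains $(S^*)^F\ne0$, so the map is zero by irreducibility. Hence $\cN$ acts on $\cT$ through $\Omega$, and $P$ has a normal subgroup $Q=C_P(Z)$ with $Q/Z=S^*$.

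Next we use triality to show that $K$ fixes $[\cV]$. Let $f\in R_2$ be the indicator function of a 5-flat. We claim that $\lambda_f+L$ is fixed by $E$. A sign change $(-1)^g\in D$ subtracts $2\lambda_{fg}$ from $\lambda_f$. A translation either fixes the flat or moves it to a disjoint one, with indicator $f'$, and then it subtracts $\lambda_{f+f'}-2\lambda_{f'}$. All these vectors lie in $L$ by \eqref{gens}, which proves the claim.

Thus $\exp(2\pi\mathrm{i}\lambda_f(0))\in S^*$. Choose $x_f\in Q$ lying over it, and put
$$y_f=\tau x_f\tau^{-1}\in\Gamma\,.$$
On $\cV_N^G$, the element $x_f$ acts as $\bi^f$, so $y_f$ acts as $\bj^f$. In particular $\bj^f$ normalizes $G$, and $y_f$ acts on $X$ accordingly. By \eqref{rel}, $\bj^f$ centralizes $I$. It acts on $G/I=E$ as conjugation by the isometry $(-1)^f$, since $E$ is faithful on $\C^U$. So $y_f$ normalizes $Z$, and induces on it the element of $K$ given by $(-1)^f$. It therefore normalizes $Z_{D'}$, and $y_f\in P$ by Lemma \ref{norm}. These $f$ span $R_2$, so $K$ fixes $[\cV]$.

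Thus $\cT^K$ is nonempty. By Lemma \ref{app} it is a torsor over $\Lambda^2U^*$, on which $\GL(U)$ acts. This action has a fixed point, because $H^1(\GL_7(2),\Lambda^2U^*)=0$ \cite{Be}. That point is fixed by $K\rtimes\GL(U)$, so its $\Omega$-orbit has odd length. Hence $\Omega$ has a fixed point in $\cT$. Being fixed by $F$, it is $[\cV]$.

The last statement follows from this uniqueness and Proposition \ref{lift}.\end{proof}

We note two more properties of $Q$. First, $X\le Q$ by Lemma \ref{norm}, since $X$ centralizes $Z$. Second, $y_f$ does not centralize $X$, so neither does $x_f$. Thus $Q$ is nonabelian, and its centre is exactly $Z$ because $Q/Z$ is irreducible.

\section{The full automorphism group}

\begin{theorem}\label{main} The holomorphic VOA $\cV$ of central charge $128$ has $\Aut(\cV)\cong E_8(2)$. Its minimal weight is $4$. Its primaries of weight $4$ form an irreducible representation of dimension $545\,925\,250$, the least dimension of a nontrivial complex representation of $E_8(2)$.\end{theorem}

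The proof occupies the rest of this section.

\subsection{Finiteness}

\begin{lemma}\label{finite} Every subgroup of index at most $2$ in $X$ has a finite $2$-group as its centralizer in $\Gamma$. Consequently $\Gamma$ is finite, and has no nontrivial normal subgroup of odd order.\end{lemma}

\begin{proof} Such a subgroup is the annihilator of some $(f,g,u)$. At least one of $f,g,f+g$ vanishes at $u$. By \eqref{tau} we may conjugate by a power of $\tau$ and assume $g(u)=0$. Then $(g,u)\in\bar E$ is singular or zero, so lies in $\bar H$ for some conjugate $H$ of $D'$. Our subgroup thus contains $Z_H$. By Lemma \ref{norm}, $C_\Gamma(Z_H)=C_P(Z_H)$. This is an extension of $Q$ by the pointwise stabilizer in $\Omega$ of a maximal totally singular subspace, so it is a finite 2-group.

Since $\cV$ is finitely generated, $\Gamma$ is a linear algebraic group \cite{DG}. Each $X$-eigenspace in its Lie algebra lies in the Lie algebra of one of these centralizers, so is zero. Hence $\Gamma$ is finite. Similarly, by coprime action, an $X$-stable subgroup of odd order is generated by its intersections with these centralizers, so is trivial.\end{proof}

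\subsection{The Sylow 2-subgroup}

\begin{lemma}\label{trace} $Z$ acts nontrivially on $\cV_4$. No singular element of $Z$ is $\Gamma$-conjugate to a nonsingular one.\end{lemma}

\begin{proof} By Theorem \ref{canon}, $P$ permutes transitively the 8255 summands of $\cV$ whose $E$-degree is a noncentral involution. Let $m$ be the dimension of the weight 4 space of each. For $0\ne f\in U^*$, the $E$-orbit sum of $e^{\lambda_f}$ is a nonzero vector of weight 4 and $G$-degree $\bi^f$. Its image under $\tau$ has $G$-degree $\bj^f$, hence $E$-degree $(-1)^f$. So $m>0$.

For $1\ne z\in Z$, the sum of $z(x)$ over all $x\in\bar E$ with $q(x)=0$ is $64(-1)^{q(z)}$. By Proposition \ref{low}, the trace of $z$ on $\cV_4$ is therefore $\dim(\cV_L^E)_4+63m$ if $z$ is singular, and $\dim(\cV_L^E)_4-65m$ if not.\end{proof}

Choose a complete flag $1=Z_0<Z_1<\cdots<Z_6=Z_D\cap Z_{D'}$. Its stabilizer $B$ in $P$ is a Sylow 2-subgroup of $P$, of order $2^{14+64+42}=2^{120}$.

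\begin{proposition}\label{sylow} $N_\Gamma(B)\le P$, and $B$ is a Sylow $2$-subgroup of $\Gamma$. The group $\Gamma$ is simple.\end{proposition}

\begin{proof} We first show that any $x\in B$ with $[x,B]\le Z_6$ lies in $Z$. Such an $x$ acts trivially on $Q/Z$, so lies in $Q$. Suppose $x\notin Z$. Then $xZ$ is a nonzero $B$-fixed vector in the half-spin module $S^*$, i.e.\ its highest weight vector. It is therefore fixed by a Levi subgroup $\GL_7(2)$ of $\Omega$. That subgroup preserves $[x,Q]$, which is nontrivial because $Z$ is the centre of $Q$. But both composition factors of $\GL_7(2)$ on $Z$ have dimension 7. This contradicts $[x,Q]\le Z_6$.

So the first seven terms of the upper central series of $B$ can be computed inside the natural module $Z$. The $B$-fixed vectors in $Z/Z_k$ form $Z_{k+1}/Z_k$ for $k\le5$, and $Z_6^\perp/Z_6$ for $k=6$. Hence these terms are $Z_1,\ldots,Z_6$ and $Z_6^\perp=Z_DZ_{D'}$.

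The singular elements of $Z_6^\perp$ form $Z_D\cup Z_{D'}$. By Lemma \ref{trace}, $N_\Gamma(B)$ preserves this set, so it permutes $Z_D$ and $Z_{D'}$. It cannot exchange them, since $C_\Gamma(Z_D)$ contains $\tau$ while $C_\Gamma(Z_{D'})$ is a 2-group. Lemma \ref{norm} now gives $N_\Gamma(B)\le P$. Thus $B$ is Sylow in its normalizer, and hence in $\Gamma$.

Let $\Gamma_1\ne1$ be normal in $\Gamma$. It has even order by Lemma \ref{finite}, so it meets $B$ nontrivially and contains the centre $Z_1$ of $B$. By irreducibility it contains $Z$, and so also $X=Z\cdot\tau Z\tau^{-1}$. As $Z<X\le Q$ and $Q/Z$ is irreducible, it contains $Q$. It then contains the conjugate $y_f\in P\setminus Q$ of $x_f$. Since $\Omega$ is simple, $P\le\Gamma_1$. The Frattini argument gives $\Gamma=\Gamma_1N_\Gamma(B)=\Gamma_1$.\end{proof}

\subsection{Identification}

\begin{proof}[Proof of Theorem \ref{main}] We know that $\Gamma$ is a finite simple group containing $P$, and that the 2-part of its order is $2^{120}$. We go through the classification (see \cite{GLS} for orders and parabolic subgroups).

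The sporadic groups and the Tits group have 2-part at most $2^{46}$.

The $P$-orbits on the nontrivial characters of $Z$ have lengths 8255 and 8128. So a faithful representation of $\Gamma$ in characteristic other than 2 has dimension at least 8128. An alternating group would thus have degree at least 8128, and its 2-part would be too large. The exceptional groups in odd characteristic have faithful representations of dimension at most 248, so are excluded.

Suppose $\Gamma$ is classical over $\F_r$ with $r$ odd, and has natural module of dimension $n$. It acts faithfully on $n\times n$ matrices by conjugation, so $n\ge91$. The order formulas then show that $\prod_{i=2}^{45}(r^{2i}-1)$ divides $|\Gamma|$. This product is divisible by $8^{44}=2^{132}$, a contradiction.

So $\Gamma$ is of Lie type in characteristic 2. By Proposition \ref{sylow}, $P$ contains the Borel subgroup $N_\Gamma(B)$, so is parabolic. Its Levi quotient is $P/Q=\Omega_{14}^+(2)$. The only groups with such a parabolic are $\Omega_{2n}^+(2)$ and $E_8(2)$. The former has 2-part $2^{n(n-1)}$, and $n(n-1)=120$ has no integer solution. Hence $\Gamma\cong E_8(2)$.

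By Proposition \ref{low}, $\cV$ agrees with its Virasoro subalgebra up to weight 3. So $\cV_4$ is the direct sum of the 2-dimensional Virasoro part and the space of primaries, and the latter has dimension at most $545\,925\,250$. By Lemma \ref{trace}, $\Gamma$ acts nontrivially on it. By \cite{Lu2}, the least degree of a nontrivial complex representation of $E_8(2)$ is
$$2+2^7+2^{11}+2^{13}+2^{17}+2^{19}+2^{23}+2^{29}=545\,925\,250\,.$$
So the space of primaries has exactly this dimension, and is irreducible.\end{proof}

The bound on $\dim\cV_4$ played no part in identifying the group. Its agreement with the minimal degree of $E_8(2)$ is therefore an independent check on the argument. Since $P$ is a maximal parabolic and $\tau$ does not normalize $Z$, we also get $\Aut(\cV)=\langle P,\tau\rangle$. As for $\cV^\natural$, the symmetries inherited from the lattice and one triality generate the whole group.

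\appendix
\section{The multiplier of the extraspecial group}

\begin{lemma}\label{app} The group $H^2(E,\C^\times)$ is an $\F_2$-space with no nonzero $F$-fixed vectors. Its $K$-fixed vectors form the $\GL(U)$-module $\Lambda^2U^*$.\end{lemma}

\begin{proof} Identify $H^2(\bar E,\C^\times)$ with the 91-dimensional space $\mathrm{Alt}(\bar E)$ of alternating forms. By the inflation-restriction sequence, inflation to $E$ has kernel $\langle b\rangle$. An extraspecial group of order $2^{2n+1}$, $n>1$, has Schur multiplier of order $2^{2n^2-n-1}$ \cite{BlE}, which here is $2^{90}$. So $H^2(E,\C^\times)=\mathrm{Alt}(\bar E)/\langle b\rangle$.

As a $\GL(U)$-module, $\mathrm{Alt}(\bar E)=\Lambda^2U\oplus\mathrm{End}(U)\oplus\Lambda^2U^*$. Here the middle component $\phi$ of a form $\beta$ is defined by $\beta(f,u)=f(\phi u)$, and $b$ corresponds to the identity. By Lemma \ref{singer}, the only $F$-fixed forms are 0 and $b$. This proves the first statement.

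Suppose $a^*\beta-\beta\in\{0,b\}$ for all $a\in K$. On a pair $f\in U^*$, $u\in U$, this difference takes the value $\beta(f,au)$. An alternating $a$ has nonzero kernel because $\dim U$ is odd, so the difference cannot be $b$. Hence it is 0 for all $a$, and $\beta$ vanishes on $U^*\times U^*$. Evaluating on $u,v\in U$ now gives $(au)(\phi v)=(av)(\phi u)$ for all $a$, that is, $u\wedge\phi v=v\wedge\phi u$. Wedging with $v$ shows that $\phi v\in\F_2v$ for all $v$, so $\phi$ is a scalar. Thus $\beta\in\langle b\rangle\oplus\Lambda^2U^*$. Conversely, all such forms are fixed by $K$.\end{proof}

\end{document}
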